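\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\T}{{\bf T}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\W}{{\cal W}}
\newcommand{\cP}{{\cal P}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tK}{\widetilde K}
\newcommand{\tg}{\tilde g}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1: }}
\newcommand{\eproof}{\hfill$\Box$\medskip}
\title{Counting the atoms of an absolutely singular center foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Write $A_2$ for the automorphism of $\T^2$ with matrix
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and put
$A_3=A_2\times{\rm id}$ on $\T^3$. In every neighborhood of $A_3$, Shub and
Wilkinson \cite{SW} found a $C^1$-open set ${\cal U}$ of volume-preserving
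$C^2$ Bernoulli diffeomorphisms whose center leaves are circles and whose
center Lyapunov exponent is positive. Ruelle and Wilkinson \cite{RW}
described how volume sits on these circles.

\head{Theorem}{\em For each $g\in{\cal U}$ there are an integer $k\geq1$ and
a set of full volume that has exactly $k$ points on each center leaf.}

\medskip

Their proof does not determine $k$. They record Katok's observation that a
symmetry of order $n$ rotating each center leaf forces $k\geq n$, and they
express doubt that $k=1$ holds even on a residual subset of ${\cal U}$.
Homburg \cite{Ho} later obtained $k=1$ on certain open sets near $A_3$. His
criterion asks for a minimal strong foliation, a periodic center leaf with
north--south dynamics, and an inequality between eigenvalues on that leaf.
Avila, Viana and Wilkinson \cite{AVW1,AVW2} proved that for accessible systems
of this kind the disintegration is either atomic or Lebesgue, whatever the
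exponent.

Here we determine $k$. It is always the order of a group of symmetries, as in
Katok's observation, and it equals $1$ on an open and dense set.

Let $M$ be a closed connected manifold with a smooth probability measure
$\mu$. Let $g$ be a $C^2$, $\mu$-preserving, dynamically coherent, partially
hyperbolic diffeomorphism of $M$ that preserves an orientation of its
one-dimensional center bundle $E^c$. We call $g$ {\em fibered} if the center
leaves are the fibers of a continuous circle bundle $\pi:M\to\T^d$, with
$\pi g=A\pi$ for a hyperbolic automorphism $A$, and if $\pi$ maps the leaves
of the strong foliations $\W^s,\W^u$ homeomorphically onto the stable and
unstable leaves of $A$. This is a $C^1$-open condition \cite{HPS,AVW2}, and
$A_3$ satisfies it. Recall that $g$ is {\em accessible} if any two points are
joined by a path made of finitely many arcs in leaves of $\W^s$ and $\W^u$.

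Let $\mu_x$ be the conditional measure of $\mu$ on $\pi^{-1}(x)$. We say that
$g$ {\em has $k$ atoms per leaf} if $\mu_x$ is equidistributed on $k$ points
for $\pi_*\mu$-almost every $x$. For ergodic $g$, this holds for some $k$ as
soon as the $\mu_x$ have atoms, and in particular when the center exponent is
not zero \cite{RW}. Let $Z(g)$ be the group of all $\mu$-preserving
homeomorphisms of $M$ that send each center leaf to itself.

\head{Theorem I}{\em Let $g$ be fibered and accessible, with $k$ atoms per
leaf.
\begin{enumerate}
\item The group $Z(g)$ is cyclic of order $k$. It acts freely, commutes with
$g$, and preserves $\W^s$ and $\W^u$.
\item For almost every $x$, the atoms of $\mu_x$ form one orbit of $Z(g)$.
\item The elements of $Z(g)$ are $C^1$ along the center leaves. If
$\dim M=3$, they are $C^1$ diffeomorphisms of $M$.
\end{enumerate}
When $|\det(A-I)|=1$, accessibility may be replaced by weak mixing. In
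particular, the conclusions hold for every $g\in{\cal U}$.}

\head{Theorem II}{\em Let $r\in\{2,3,\dots,\infty\}$. The space of $C^r$
fibered diffeomorphisms of $(M,\mu)$ has a $C^1$-open and $C^r$-dense subset
whose elements have one atom per leaf. For each of them, some set of full
volume meets every center leaf in exactly one point.}

\medskip

In \cite{RW}, a map $g\in{\cal U}$ is shown to be measurably isomorphic to a
$k$-point extension of its base. By Theorem I, this extension is a covering
map.

\head{Corollary}{\em Under the hypotheses of Theorem I, $g$ is a $k$-fold
cyclic cover of a homeomorphism of $M/Z(g)$. With the quotient measure, this
homeomorphism is isomorphic through $\pi$ to $(\T^d,\pi_*\mu,A)$.}

\head{Remark}Every value of $k$ occurs. Let $v=(1+\sqrt5,2)$, an expanding
eigenvector of $A_2$ with eigenvalue $\lambda$. Katok's examples in \cite{RW}
are $g=j_{a,n}\circ h_b$, where
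\begin{align*}
h_b(x,y,z)&=(A_2(x,y),\ z+x+y+b\sin2\pi y),\\
j_{a,n}(x,y,z)&=((x,y)+a\cos(2\pi nz)\,v,\ z).
\end{align*}
Take $b>0$ small and then $a>0$ small. Then $g$ is accessible, because $h_b$
is stably so, and its center exponent is positive \cite{SW,RW}. The group
$Z(g)$ contains the translation $z\mapsto z+1/n$. As $A_2-I$ is unimodular, a
fixed point of $g$ has $(x,y)=a\cos(2\pi nz)v/(1-\lambda)$, and the third
coordinate then forces $\cos2\pi nz=0$. At these $2n$ points, the determinant
of $I-Dg$ on the plane spanned by $v$ and the vertical is
$2\pi na(3+\sqrt5+4\pi b)\sin2\pi nz$. So exactly $n$ fixed points attract in
the center direction. Since $Z(g)$ acts freely on them, $g$ has exactly $n$
atoms per leaf.

\head{Remark}Ergodicity and a positive exponent, which suffice in \cite{RW},
do not suffice for Theorem I. An example is given at the end of Section 1.
We do not address the smoothness of $Z(g)$ beyond $C^1$.

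\section{Proof of Theorem I}

We shall deduce Theorem I from a topological statement, Theorem III below.
We begin with notation and the known results that we use.

Let $\R^d=V^s\oplus V^u$ be the splitting of $A$, and let $m$ be Lebesgue
measure on $\T^d$. For $s\in V^s$, let $S_sp$ be the point of $\W^s(p)$ over
$\pi(p)+s$. Define $U_up\in\W^u(p)$ for $u\in V^u$ in the same way. These are
continuous actions of $V^s$ and $V^u$, and
$$gS_s=S_{As}\,g,\qquad gU_u=U_{Au}\,g.$$
Let $G^u$ be the group generated by $g$ and the $U_u$, and $G^s$ the group
generated by $g$ and the $S_s$. Passing to $g^{-1}$ exchanges their roles.

The universal cover $\tM$ is a bundle of oriented lines over $\R^d$. Its deck
group $\Gamma$ is a central extension of $\Z^d$ by $\langle T\rangle$, where
$T$ moves each fiber up by one turn. The actions $S$ and $U$ lift to actions
commuting with $\Gamma$. We fix a lift $\tg$ of $g$. If $F$ is a fiber of
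$\tM$, then $(s,u,p)\mapsto S_sU_up$ and $(s,u,p)\mapsto U_uS_sp$ are
homeomorphisms $V^s\times V^u\times F\to\tM$. If $g$ is accessible, then
$\Gamma$, $S$ and $U$ together act transitively on $\tM$.

An {\em arc} is an interval $J=[p,q]$, with $p\leq q$, in a fiber of $\tM$,
taken modulo $\Gamma$. It is determined by its initial point in $M$ and its
length $|J|$, so the space of arcs is $M\times[0,\infty)$. The groups $G^s$
and $G^u$ act on this space. We say that $J$ {\em shrinks} if $|g^nJ|\to0$ as
$n\to+\infty$. Put $\phi=\log\|Dg|E^c\|$, so that the center exponent of an
ergodic measure $\eta$ is $\lambda^c(\eta)=\int\phi\,d\eta$.

\begin{itemize}
\item[(F1)] The maps $S_s$ and $U_u$ are orientation-preserving $C^1$
diffeomorphisms between fibers, with derivatives jointly continuous in the
point and the parameter. Hence $S_sJ$ shrinks whenever $J$ does. The function
$\phi$ is $\alpha$-H\"older for some $\alpha>0$. The foliations $\W^s,\W^u$
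are absolutely continuous and have H\"older holonomy. See \cite{PSW,BW}.

\item[(F2)] If $g$ is accessible, then it is a $K$-system, and so it is weakly
mixing \cite{BW}.

\item[(F3)] Let $\eta$ be ergodic with $\lambda^c(\eta)<0$. Then the
conditional measures $\eta_x$ are equidistributed on finite sets of constant
cardinality. There are $c<1$ and a measurable function $r>0$ such that, for
$\eta$-almost every $p$, the arc $J$ of radius $r(p)$ around $p$ satisfies
$|g^nJ|\leq c^n$ for all $n\geq0$ \cite{RW}.

\item[(F4)] Let $\eta$ be ergodic with $\pi_*\eta=m$ and $\lambda^c(\eta)=0$.
Then $\eta$ has a disintegration $x\mapsto\eta_x$ that is weakly continuous on
$\T^d$ and equivariant under $g$, $S$ and $U$ \cite[Theorem D]{AV}.

\item[(F5)] Let $g$ be accessible with $\lambda^c(\mu)=0$. Then there is a
weakly continuous family of probability measures $\hat\mu_p$ on the fibers
through the points $p\in M$, equivariant under $g$, $S$ and $U$, such that
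$\hat\mu_p=\mu_{\pi(p)}$ for $\mu$-almost every $p$. This is
\cite[Theorem C]{ASV}, applied as in \cite{AVW2} to $g\times g$ on the bundle
$\{(p,q):\pi p=\pi q\}$ over $M$.
\end{itemize}

\head{Theorem III}{\em If $g$ is fibered and accessible, then every orbit of
$G^u$ and every orbit of $G^s$ is dense in $M$.}

\medskip

Crovisier and Potrie \cite{CP} obtain minimality of the strong foliations for
a $C^1$-open and dense set of conservative, non-Anosov systems with
one-dimensional center. We need a statement about {\em every} accessible
fibered map, since by Theorem II the maps with $k>1$ are exceptional. The
proof of Theorem III is in Section 3 and does not use the lemmas of this
section. The weakly mixing case of Theorem I is also treated there. Until the
last remark of the present section, $g$ is accessible.

The first lemma is an elementary case of the invariance principle of
\cite{AV}.

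\begin{lemma}\label{inv}
Let $\eta$ be ergodic with $\lambda^c(\eta)<0$, and let $a(x)=\supp\eta_x$.
There is a set $X$ of full $\pi_*\eta$-measure such that $U_u\,a(x)=a(x+u)$
whenever $u\in V^u$ and $x,x+u\in X$.
\end{lemma}

\head{Proof}By Lusin's theorem, there is a compact set $Y\subset\T^d$ of
measure greater than $1/2$ on which $a$ is continuous, and over which
$r\geq r_0>0$ at all the atoms. Let $X$ be the set of points along whose orbit
$a$ is $g$-equivariant and whose backward orbit visits $Y$ with frequency
greater than $1/2$. If $x,x+u\in X$, then $A^{-n}x$ and $A^{-n}(x+u)$ both lie
in $Y$ for infinitely many $n$. For large such $n$, each point of
$U_{A^{-n}u}\,a(A^{-n}x)$ is within $r_0$ of $a(A^{-n}(x+u))$ along the fiber.
Applying $g^n$, we see that each point of $U_u\,a(x)$ is within $c^n$ of
$a(x+u)$. So $U_u\,a(x)\subset a(x+u)$, and the two sets have the same
cardinality.\eproof

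Define
$$\cP^u=\{J:\inf_{h\in G^u}|hJ|=0\},\qquad
\cP^s=\{J:\inf_{h\in G^s}|hJ|=0\},$$
and let $E(J)=\{u\in V^u:U_uJ\mbox{ shrinks}\}$.

\begin{lemma}\label{good}
Let $\eta$ be ergodic with $\lambda^c(\eta)<0$.
\begin{itemize}
\item[(a)] If $\pi_*\eta=m$, then $E(J)$ has positive Lebesgue measure for
every $J\in\cP^u$.
\item[(b)] If $\eta=\mu$, then $\{U_up:u\in E(J)\}$ has positive volume in
$\W^u(p)$ for every $J\in\cP^u$ with initial point $p$.
\end{itemize}
In either case $\cP^u$ is open.
\end{lemma}

\head{Proof}Call an arc {\em good} if it has the property asserted in the case
at hand. The set of good arcs is $G^u$-invariant and contained in $\cP^u$.

Choose a compact set $\Lambda$ with $\eta(\Lambda)>0$ on which
$r\geq r_0>0$. Let $V$ be a small neighborhood of a point $z\in\Lambda$, and
let $J$ be an arc starting at $p\in V$. For $w\in\Lambda\cap V$, write
$\pi(w)+s=\pi(p)+u$ with $s$ and $u=u(w)$ small. If $V$ and $|J|$ are small
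enough, then $S_{-s}U_uJ$ lies within $r_0$ of $w$, and so $u(w)\in E(J)$.

In case (a), take $z$ in the support of $\eta|\Lambda$. Then
$m(\pi(\Lambda\cap V))>0$, and the $u(w)$ fill a set of positive measure by
Fubini's theorem.

In case (b), take $\Lambda$ inside a Pesin block. By absolute continuity of
$\W^u$, we can choose $z$ so that all its neighborhoods in $\W^u(z)$ meet
$\Lambda$ in positive leaf volume. By (F1) and (F3), each $w\in\Lambda$ has a
neighborhood of uniform size in its center-stable leaf that is exponentially
contracted, and that therefore lies in its Pesin stable manifold. So the map
$w\mapsto U_{u(w)}p$, defined on $\Lambda\cap V\cap\W^u_{loc}(z)$, is a
holonomy of the Pesin stable lamination. By Pesin's absolute continuity theorem
\cite[Section 8.6]{BP}, its image has positive volume in $\W^u(p)$.

In both cases, all sufficiently short arcs starting in $V$ are good. By
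Theorem III, finitely many $G^u$-translates of $V$ cover $M$. Hence there is
$\delta>0$ such that every arc shorter than $\delta$ is good. It follows that
$\cP^u$ equals the set of good arcs, and also equals the open set
$G^u\{J:|J|<\delta\}$.\eproof

We now construct a symmetry. Its definition is modeled on the one that Ghys
\cite{Gh} uses for minimal group actions on the circle. The result is an
analogue of Antonov's theorem \cite{An} on independent random circle maps.
The use of (F4) and of the endpoints of basins to produce exponents of both
signs comes from \cite{HHTU}.

\begin{prop}\label{theta}
Suppose that some arc of positive length shrinks. Then there is a
homeomorphism $\theta$ of $\tM$, preserving each fiber and its orientation and
commuting with $\Gamma$, $\tg$, $S$ and $U$, such that
$$[p,q]\in\cP^u\iff q<\theta(p).$$
\end{prop}

\head{Proof}In this proof we work over $m$, which may be singular to
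$\pi_*\mu$. Call an ergodic measure $\eta$ a {\em lift} if $\pi_*\eta=m$.
Lifts exist because the fibers are compact and $m$ is ergodic.

No lift has zero exponent. Otherwise, take the family $\eta_x$ given by (F4).
By accessibility, each $\eta_x$ has full support in its fiber. For the same
reason the function $p\mapsto\eta_{\pi p}(\{p\})$ is constant, and hence zero.
By continuity and compactness, short arcs then have uniformly small mass. Since
$g$ preserves these masses, no arc of positive length shrinks, contrary to the
hypothesis.

Let $\eta$ be a lift with negative exponent. For $\eta$-almost every $p$, the
union of the shrinking arcs through $p$ is a bounded interval with endpoints
$b_-(p)<p<b_+(p)$. Call $[b_-(p),b_+(p)]$ the {\em basin} of $p$. The union
of two intersecting shrinking arcs shrinks. So every arc in the interior of a
basin shrinks, while an endpoint of a basin is interior to no shrinking arc.
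The maps $b_\pm$ are measurable and commute with $g$, so the measures
$(b_\pm)_*\eta$ are lifts. By (F3) their exponents are not negative, and
therefore they are positive. Applied to $g^{-1}$, the same construction turns
a lift with positive exponent into one with negative exponent. Thus lifts of
both signs exist. Lemma~\ref{good}(a) applies to $g$ and to $g^{-1}$, and both
$\cP^u$ and $\cP^s$ are open.

Fix a lift $\eta$ with negative exponent, and let ${\cal B}(x)$ be the finite
set of basins of the atoms of $\eta_x$. Apply Lemma~\ref{inv} to $g^{-1}$ and
$(b_\pm)_*\eta$. For $x$ and $x+s$ in a set of full $m$-measure, $S_s$ carries
the left endpoints of ${\cal B}(x)$ onto those of ${\cal B}(x+s)$, and likewise
the right endpoints. Each basin runs from a left endpoint to the next right
endpoint strictly above it. Hence $S_s{\cal B}(x)={\cal B}(x+s)$. Since $m$ is
invariant under translations, the probability measure
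$$\zeta=\int\frac1{\#{\cal B}(x)}\sum_{J\in{\cal B}(x)}\delta_J\ dm(x)$$
on the space of arcs is $G^s$-invariant. It has compact support.

By Poincar\'e recurrence, $\zeta$-almost no arc shrinks under $g^{-1}$. By
Fubini's theorem, for $\zeta$-almost every $J$, the set of $s$ such that $S_sJ$
shrinks under $g^{-1}$ has measure zero. Lemma~\ref{good}(a) for $g^{-1}$ gives
$\zeta(\cP^s)=0$, and so
\begin{equation}\label{e1}
\supp\zeta\cap\cP^s=\emptyset.
\end{equation}
On the other hand,
\begin{equation}\label{e2}
[p,q]\in\supp\zeta,\quad p<p'<q'<q\quad\Longrightarrow\quad[p',q']\in\cP^u.
\end{equation}
Indeed, take a basin $B$ close to $[p,q]$, and small $s,u$ such that $U_uS_sB$
lies in the fiber of $p$. Then $U_{-u}[p',q']$ lies in the interior of $S_sB$,
and so it shrinks.

For $*\in\{s,u\}$ and $p\in\tM$, put
$\theta^*(p)=\sup\{q:[p,q]\in\cP^*\}$. The set $\cP^*$ is open and contains all
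subarcs of its elements. Therefore $p<\theta^*(p)\leq Tp$, and $[p,q]\in\cP^*$
exactly when $q<\theta^*(p)$. Moreover $\theta^*$ is nondecreasing on fibers,
and the function $p\mapsto|[p,\theta^*(p)]|$ is lower semicontinuous. Both maps
commute with $\Gamma$ and $\tg$. In addition, $\theta^s$ commutes with $S$, and
$\theta^u$ commutes with $U$.

The initial points of the arcs in $\supp\zeta$ form a closed $G^s$-invariant
set, which is $M$ by Theorem III. Given $p$, choose $[p,q]\in\supp\zeta$. By
(\ref{e1}) and (\ref{e2}),
$$\theta^s(p)\leq q\leq\theta^u(p+),$$
where $p+$ denotes the limit from above in the fiber. The same argument for
$g^{-1}$ gives $\theta^u(p)\leq\theta^s(p+)$. Consequently
$$\theta(p):=\theta^u(p+)=\theta^s(p+)$$
commutes with $\Gamma$, $\tg$, $S$ and $U$.

We now use three times that this group is transitive on $\tM$. Being monotone,
$\theta$ is continuous along the fiber at some point, and hence at all points.
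Thus $\theta=\theta^u$. Being semicontinuous, $\theta$ then has a point of
continuity in $\tM$, and so it is continuous. Finally, if $\theta$ were
constant on an interval of a fiber, it would be locally constant on every
fiber, which contradicts $\theta T=T\theta$. So $\theta$ is a
homeomorphism.\eproof

\head{Proof of Theorem I for accessible $g$}Let $\sigma$ send each atom of
$\mu_x$ to the next one in the positive direction. We use the same letter for
the corresponding map of $\tM$, where $\sigma^k=T$. The map $\sigma$ is defined
almost everywhere, preserves $\mu$ and commutes with $g$. We claim that
{\em $\sigma$ agrees almost everywhere with a continuous map that commutes with
$S$ and $U$.}

Suppose first that $\lambda^c(\mu)\neq0$. Replacing $g$ by $g^{-1}$ if
necessary, assume $\lambda^c(\mu)<0$. By (F3), Proposition~\ref{theta} applies.
Since $\theta$ moves all points up by a length bounded away from zero, there is
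a unique integer $j\geq0$ with
$$\theta^j(p)\leq\sigma(p)<\theta^{j+1}(p).$$
By ergodicity, $j$ is constant almost everywhere. The arc
$J(p)=[p,\theta^{-j}\sigma(p)]$ belongs to $\cP^u$ and satisfies
$gJ(p)=J(gp)$. Its length is either zero almost everywhere or positive almost
everywhere.

Suppose that it is positive. By recurrence and Lemma~\ref{inv}, there is a set
$\Sigma$ of full volume such that $J(p)$ does not shrink for $p\in\Sigma$, and
such that $U_uJ(p)=J(U_up)$ whenever $p,U_up\in\Sigma$. By absolute continuity
of $\W^u$, there is $p\in\Sigma$ such that $\Sigma$ has full volume in
$\W^u(p)$. Then $J(p)$ contradicts Lemma~\ref{good}(b). Hence $\sigma=\theta^j$
almost everywhere.

Suppose now that $\lambda^c(\mu)=0$, and take $\hat\mu_p$ from (F5). For almost
every $p$, this measure is equidistributed on $k$ points, one of which is $p$.
By accessibility the same is true for every $p$. The map that sends $p$ to the
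next atom of $\hat\mu_p$ is continuous, commutes with $S$ and $U$, and equals
$\sigma$ almost everywhere. This proves the claim.

From now on $\sigma$ denotes the continuous map. The identities
$\sigma\tg=\tg\sigma$ and $\sigma^k=T$ hold everywhere, and $\sigma(p)>p$. So
$p<\sigma^i(p)<Tp$ for $0<i<k$. Thus $\sigma$ generates a subgroup of $Z(g)$ of
order $k$ that acts freely on $M$. Any $\psi\in Z(g)$ preserves almost every
$\mu_x$, by uniqueness of the disintegration. So the disjoint closed sets
$\{\psi=\sigma^i\}$, $0\leq i<k$, cover a set of full volume, and hence cover
$M$. As $M$ is connected, $\psi$ is a power of $\sigma$. This proves 1 and 2.

Being monotone on fibers, $\sigma$ is differentiable along the fiber at some
point. By (F1) and transitivity, it is so at every point. The derivative is a
pointwise limit of continuous functions on $M$, so it has a point of
continuity. By the chain rule and transitivity, it is continuous everywhere.

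Let $\dim M=3$, and identify $V^u$ with $\R$. Let $m_p$ be the measure on
$\W^u(p)$ whose density at $q$, with respect to length, is
$$\prod_{n\geq1}\frac{\|Dg|E^u(g^{-n}p)\|}{\|Dg|E^u(g^{-n}q)\|}.$$
Up to scalars, these are the conditional measures of $\mu$ along $\W^u$
\cite{LY}. Since $\sigma$ preserves $\mu$ and commutes with $U$, we have
$\sigma_*m_p=c(p)\,m_{\sigma p}$ for almost every $p$, where
$$c(p)=m_p(U_{[0,1]}p)\big/m_{\sigma p}(U_{[0,1]}\sigma p).$$
Both sides depend continuously on $p$, so the identity holds for all $p$. Hence
$\sigma$ has the continuous derivative $1/c(p)$ along $\W^u$. The same argument
applies to $\W^s$. A map with continuous derivatives along the three transverse
foliations $\W^s,\W^c,\W^u$ is $C^1$. This proves 3.\eproof

\head{Remark}Here is an ergodic fibered map of $\T^3$ over $A_2$, with positive
center exponent, for which Theorem I fails.

Let $w_0=0$, and let $w_1$ have period $2$ under $A_2$. For $i=0,1$, let $f_i$
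be a smooth function on $\T^2$, supported very near $w_i$, with $f_i(w_i)=0$
and $\partial_vf_i(w_i)=1$. Let $\chi_1$ be smooth on $\T$, positive on
$(0,\frac12)$ and zero on $[\frac12,1]$, and put
$\chi_0(z)=\chi_1(z)+\chi_1(z+\frac12)$. With $\Phi=f_0\chi_0+f_1\chi_1$, the
vector field $(-\partial_z\Phi\cdot v,\ \partial_v\Phi)$ is tangent to the
planes spanned by $v$ and the vertical, and it preserves area in them. Let $g$
be its time-$\epsilon$ map, for small $\epsilon>0$, followed by
$(w,z)\mapsto(A_2w,z+\frac12)$.

The circles $\{w_i\}\times\T$ are center leaves. On the first, the periodic
points of $g$ are $z=0$ and $z=\frac12$. On the second, the fixed set of $g^2$
is the interval $[\frac12,1]$. So every homeomorphism of the second circle that
commutes with $g^2$ has a fixed point. It remains to see that $g$ is ergodic,
with positive exponent and $k\geq2$.

The tori $z=0$ and $z=\frac12$ are accessibility classes, and $g$ is not
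conjugate to the product of $A_2$ with a rotation. In this situation Hammerlindl
\cite{Ha} shows that, for some $n$, the non-open accessibility classes are
$g^n$-invariant tori tangent to $E^s\oplus E^u$, and $g^n$ is ergodic on each
component of their complement. Such a torus meets $\{w_0\}\times\T$ in a finite
nonempty set of periodic points, so it is one of our two tori. Hence $g^2$ is
ergodic on each of the two slabs between them, and $g$ is ergodic.

The center and unstable exponents add up to $\log\lambda$. By Pesin's formula,
the normalized volume of a slab has entropy at least $2\log\lambda$ under
$g^2$, with strict inequality if the center exponent is negative. Circle
fibers carry no entropy, and $m$ is the unique measure of maximal entropy
$2\log\lambda$ for $A_2^2$. So each of the two measures projects to $m$, and
the center exponent is nonnegative. If it were zero, (F4) for $g^2$ would give
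conditional measures carried by $\{0,\frac12\}$ over $w_0$. By holonomy
invariance they would all be carried by the two tori, which is absurd. So the
exponent is positive, and almost every $\mu_x$ has atoms in both slabs.

\section{Proof of Theorem II}

Let ${\cal V}$ be the set of accessible fibered $C^r$ diffeomorphisms having a
periodic center leaf $W$ with the following property: the first return map of
$W$ has a fixed point, and its fixed points are hyperbolic with pairwise
distinct multipliers. Accessibility is $C^1$-open when the center is
one-dimensional \cite{Di}, and $W$ is normally hyperbolic. So ${\cal V}$ is
$C^1$-open.

Let $g\in{\cal V}$. If $\lambda^c(\mu)\neq0$, the disintegration is atomic by
(F3). If $\lambda^c(\mu)=0$, let $p\in W$ be fixed by the return map. The
measure $\hat\mu_p$ of (F5) is invariant under that map, so it is carried by
the finitely many fixed points. By accessibility all the measures $\hat\mu_q$
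are atomic. In both cases Theorem I applies. An element of $Z(g)$ restricts to
a $C^1$ diffeomorphism of $W$ commuting with the return map. It preserves
multipliers, and so it fixes each fixed point. Since $Z(g)$ acts freely, $k=1$.
Adding one point on each leaf of a null family gives a set of full volume that
meets every leaf once.

It remains to prove density. A $C^r$-generic fibered $g$ is accessible
\cite{HHU}, has periodic points \cite{GS}, and has only hyperbolic periodic
points \cite{Ro}. Let $o$ be a periodic point of such a map. Since ${\cal V}$
is invariant under inversion, we may suppose that $o$ attracts an open interval
$I$ of its center leaf. The $G^u$-orbit of $o$ is then the unstable manifold of
the orbit of $o$. By Theorem III, it meets the open set
$$\{U_uS_sw:\ u\in V^u,\ s\in V^s\setminus\{0\},\ w\in I\}.$$
So it contains a point $z=S_sw$ with $s\neq0$ and $w\in I$. This is a transverse
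homoclinic point of the orbit of $o$. Its projection $\pi(z)=\pi(o)+s$ is
homoclinic and not periodic, so it lies at a positive distance from
$\{A^i\pi(z):i\neq0\}$.

Take a long segment of the orbit of $z$ that passes through $z$ and that begins
and ends near $o$. The Anosov closing lemma gives a point $p$ with $g^np=p$
that shadows this segment, where $n$ is its length. The point $A^i\pi(p)$ is
close to $\pi(z)$ for only one residue $i$ modulo $n$. Hence $n$ is the least
period of the leaf $W$ through $p$, and $p$ is fixed by the first return map of
$W$.

The fixed points of this return map are hyperbolic and finite in number, and
they lie on distinct $g$-orbits. A $C^r$-small volume-preserving perturbation,
supported near these points and fixing them, makes their center multipliers
distinct. It creates no new fixed point on the continuation of $W$. The
perturbed map belongs to ${\cal V}$.\eproof

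\section{Proof of Theorem III}

It suffices to treat $G^u$. Avila, Crovisier and Wilkinson \cite{ACW} showed
that an unstable lamination contains a center-unstable disk if it has two
properties. Its leaves must cross when viewed along $\W^s$, and it must satisfy
the center expansion condition SH of Pujals and Sambarino \cite{PS}. We show
that in our setting accessibility and preservation of volume force both
crossing and expansion on any proper minimal set. We then adapt the argument
of \cite{ACW}, giving a complete proof of the version we need.

Let $L$ be an unstable leaf in $\tM$, and let $p\in\tM$. There is a unique $s$
such that the fiber of $S_sp$ meets $L$, and it does so in one point. We say
that $p$ is {\em above} or {\em below} $L$ if $S_sp$ is strictly above or
strictly below that point. These conditions are open and $S$-invariant. A leaf
$L'$ {\em crosses} $L$ if it has points both above and below $L$. We write
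$L\leq L'$ if no point of $L'$ is below $L$. After projection along $\W^s$,
unstable leaves become graphs over $V^u$, and $\leq$ becomes their pointwise
order. So $\leq$ is transitive, and any two leaves that do not cross are
comparable. All these notions are invariant under the group
$G=\langle\Gamma,\tg\rangle$.

Put $D=|\det(A-I)|$, and write $\tK$ for the preimage in $\tM$ of a set
$K\subset M$. Translation numbers are used for a related purpose in \cite{Ha}.

\begin{lemma}\label{height}
Let $g$ be fibered and weakly mixing. Let $K$ be a nonempty $G^u$-invariant set
such that no two leaves of $\tK$ cross. Then there are a homomorphism
$t:G\to\frac1D\Z$ with $t(T)=1$ and a function $H:\tM\to\frac1D\Z$ with
$$H(hp)=H(p)+t(h)\qquad(h\in G).$$
The function $H$ is locally bounded, lower semicontinuous, $S$-invariant and
nondecreasing on fibers.
\end{lemma}

\head{Proof}Fix a leaf $L\subset\tK$. For $h\in G$, let $\tau(h)$ be the
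largest integer $n$ with $T^nL\leq hL$. All leaves of $\tK$ are comparable, so
$\tau(h)$ exists and
$$T^{\tau(h)}L\leq hL\leq T^{\tau(h)+1}L.$$
Since $T$ is central in $G$, we get $|\tau(hh')-\tau(h)-\tau(h')|\leq2$. The
group $G$ is solvable, and a homogeneous quasimorphism of an amenable group is
a homomorphism \cite{Ca}. So $t(h)=\lim\tau(h^n)/n$ is a homomorphism at
bounded distance from $\tau$, and $t(T)=1$.

The commutators of $\tg$ with the elements of $\Gamma$ project onto
$(A-I)\Z^d$, which contains $D\Z^d$. So for $\gamma\in\Gamma$, the element
$\gamma^D$ is the product of a commutator and a power of $T$. Therefore
$t(\Gamma)\subset\frac1D\Z$. Define
$$H(p)=\sup\{t(h):h\in G,\ p\mbox{ is above }hL\}.$$
This function is finite and locally bounded, because $t-\tau$ is bounded. Its
equivariance, semicontinuity, $S$-invariance and monotonicity follow from the
definition. The function $e^{2\pi iDH}$ descends to an eigenfunction of $g$ on
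$M$, with eigenvalue $e^{2\pi iDt(\tg)}$. By weak mixing,
$t(\tg)\in\frac1D\Z$. So $t$, and hence $H$, takes values in
$\frac1D\Z$.\eproof

\begin{lemma}\label{cross}
If $g$ is accessible and $K$ is a nonempty $G^u$-invariant set, then two leaves
of $\tK$ cross.
\end{lemma}

\head{Proof}Otherwise Lemma~\ref{height} applies, by (F2). On any bounded open
set, $H$ attains its maximum on a nonempty open subset. So $H$ is locally
constant on an open dense set $\Omega$.

Let $p\in\Omega$ project to a backward recurrent point. There are
$h_i=\gamma_i\tg^{-n_i}$, with $\gamma_i\in\Gamma$ and $n_i\to\infty$, such that
$h_ip\to p$. For any $u$, we also have $h_iU_up=U_{A^{-n_i}u}h_ip\to p$. Hence
$H(h_iU_up)=H(h_ip)$ for large $i$, and so $H(U_up)=H(p)$.

Such points $p$ are dense, since $g$ preserves volume. Therefore the closure of
the open set $\{H>0\}$ is invariant under $U$ as well as under $S$. This closure
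is neither empty nor all of $\tM$. Its boundary is thus nonempty, nowhere dense,
and invariant under $S$ and $U$. The projection of the boundary to $M$ is a
nonempty meager union of accessibility classes, which contradicts
accessibility.\eproof

Write $\phi_n=\sum_{j<n}\phi\circ g^j$.

\begin{lemma}\label{SH}
Let $g$ be accessible, and let $K\neq M$ be nonempty, closed and
$G^u$-invariant. There are $\kappa,C_0>0$ such that for each $p\in K$ some point
$q=U_up$ with $|u|\leq2$ satisfies
\begin{equation}\label{exp}
\phi_n(g^jq)\geq2\kappa n-C_0\qquad\mbox{for all }j,n\geq0.
\end{equation}
\end{lemma}

\head{Proof}A Gibbs $u$-state is an invariant probability measure with
absolutely continuous conditional measures along $\W^u$. Its support is
$\W^u$-saturated, and its ergodic components are Gibbs $u$-states. Every limit
of Ces\`aro averages of the iterates of normalized volume on an unstable disk is
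a Gibbs $u$-state. See \cite[Section 11.2]{BDV} for these facts. We also use the
theorem of Ledrappier and Young \cite{LY}: for a $C^2$ diffeomorphism, the
entropy of an ergodic measure equals the sum of its positive exponents if and
only if its conditional measures on Pesin unstable manifolds are absolutely
continuous, and in that case their densities are positive.

Suppose that an ergodic Gibbs $u$-state $\eta$ on $K$ has
$\lambda^c(\eta)\leq0$. Its Pesin unstable manifolds are leaves of $\W^u$, so
its entropy is the sum of its positive exponents. Since $g$ preserves volume,
the sum of all the exponents of $\eta$ is zero. So the entropy formula holds for
$g^{-1}$ too, and $\eta$ has positive densities along its Pesin stable
manifolds. These contain the leaves of $\W^s$. Thus $\supp\eta\subset K$ is
saturated by both strong foliations, contradicting accessibility. We conclude
that $\int\phi\,d\eta>0$ for every Gibbs $u$-state $\eta$ on $K$.

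Since $\phi$ is H\"older, there is $B$ such that $|\phi_n(q)-\phi_n(q')|\leq B$
whenever $g^nq'=U_ug^nq$ with $|u|\leq2$. By the previous paragraph, for each
$p\in K$ there are $u$ and $n\geq1$ with
$$|u|\leq1,\qquad\|A^{-n}|V^u\|\leq\tfrac12,\qquad\phi_n(U_up)>B+1.$$
By compactness, $n$ can be bounded independently of $p$.

Start with $p_0=p$. Choose such a pair $u_i,n_i$ for $p_i$, and put
$p_{i+1}=g^{n_i}U_{u_i}p_i$. Let $N_i=\sum_{j<i}n_j$, let
$u=\sum_iA^{-N_i}u_i$, and let $q=U_up$. Then $|u|\leq2$, and
$g^{N_{i+1}}q=U_{u'}p_{i+1}$ for some $|u'|\leq2$. Hence
$\phi_{n_i}(g^{N_i}q)>1$ for every $i$. As the $n_i$ are bounded, (\ref{exp})
follows.\eproof

\head{Proof of Theorem III}Let $K$ be minimal among the nonempty closed
$G^u$-invariant sets, and suppose that $K\neq M$. Call a point {\em expanding}
if it satisfies (\ref{exp}). We shall show that $K$ contains an arc of positive
length.

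The points of $K$ whose lifted leaf is crossed by a leaf of $\tK$ form a
relatively open $G^u$-invariant set. By Lemma~\ref{cross} and minimality, this
set is $K$. By compactness, there are $R,\delta_0>0$ with the following
property.

\begin{itemize}
\item[$(*)$] For each $p\in\tK$ there are $q\in\tK$ and $|s|\leq R$ such that
$S_sq$ lies in the fiber of $p$, and such that the signed length $\Delta(u)$
from $U_up$ to $S_sU_uq$ takes, on the ball $|u|<R$, both a negative value and a
value greater than $\delta_0$.
\end{itemize}

An {\em $n$-chain} is a sequence $p_0<\dots<p_n$ in one fiber of $\tM$. Its
{\em gaps} are the numbers $|[p_{i-1},p_i]|$, and its {\em length} is their sum.
Its {\em distortion} is the logarithm of the largest ratio of two gaps, or zero
if $n=0$. Given a chain, let $\ell_j$ be the length of its image under $\tg^j$.
The following estimates are uniform in $n$.

\begin{itemize}
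\item[(i)] For $u$ in a bounded set, $U_u$ changes the length by a bounded
factor. It increases the distortion by an amount that tends to zero with the
length.
\item[(ii)] The map $\tg^N$ increases the distortion by at most
$C\sum_{j<N}\ell_j^\alpha$.
\item[(iii)] There is $\ell_*>0$ with the following property. If $p_0$ is
expanding and $0<\ell_0<\ell\leq\ell_*$, then there is a first $N$ with
$\ell_N\geq\ell$. For this $N$ we have $\ell_N\leq C\ell$, and $\tg^N$ increases
the distortion by at most $C\ell^\alpha$.
\end{itemize}

The first two follow from (F1). For (iii), choose $\ell_*$ so that $\phi$ varies
by at most $\kappa$ on arcs of length $\ell_*$. As long as
$\ell_0,\dots,\ell_{N-1}<\ell$, inequality (\ref{exp}) gives
$\ell_N\geq e^{\kappa(N-j)-C_0}\ell_j$ for $j<N$. So the first time $N$ exists,
and the sum in (ii) is bounded by a geometric series.

Call a sequence of $n$-chains {\em fine} if their lengths and distortions tend
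to zero. We claim that {\em for every $n$ there is a fine sequence of $n$-chains
contained in $\tK$.} This is trivial for $n=0$. Given such a sequence for $n$,
we modify each of its terms in three steps. All limits are taken along the
sequence.

\medskip\noindent{\em Adding a point.}
Apply $(*)$ at the last point $p_n$. Let $\delta(u)$ be the first gap of the
image of the chain under $U_u$. If $n=0$, let $\delta$ instead be a positive
constant that tends to zero along the sequence. Far enough along the sequence,
the continuous function $\Delta/\delta$ takes values below $0$ and above $1$ on
the ball $|u|<R$. So it equals $1$ at some $u_0$.

Apply Lemma~\ref{SH} at $\tg^jU_{u_0}p_0$ for large $j$. This gives $u$
arbitrarily close to $u_0$ such that a forward iterate of $U_up_0$ is expanding.
For $u$ close enough to $u_0$, the $(n+1)$-chains
$$U_up_0<\dots<U_up_n<S_sU_uq$$
form a fine sequence. Their first $n+1$ points lie in $\tK$. The $j$th iterate
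of the last point is within $C\nu^j$ of $\tK$, where $\nu<1$ bounds the stable
contraction rate. For each of these chains, (iii) shows that $\ell_j$ does not
tend to zero as $j\to\infty$.

\medskip\noindent{\em Approaching $\tK$.}
Since $\W^u$ has H\"older holonomy, there is $\vartheta\in(0,1)$ such that
$d(U_uy,\tK)\leq C\,d(y,\tK)^\vartheta$ for all $y$ and all $|u|\leq2$. Fix
$\omega$ with $\nu^\vartheta<\omega<1$. Let $N$ be the first time at which
$\ell_N\geq\omega^N$. Since $\ell_j\leq C^j\ell_0$ and $\ell_0\to0$, we have
$N\to\infty$. Also $\ell_N\leq C\omega^N$, and by dominated convergence
$$\sum_{j<N}\ell_j^\alpha\leq
\sum_{j\geq0}\min(C^j\ell_0,\omega^j)^\alpha\to0.$$
Apply $\tg^N$, and then a map $U_u$ with $|u|\leq2$ that makes the first point
expanding. By (i) and (ii), the sequence is still fine. Its lengths are
comparable to $\omega^N$, and its last point $y$ is within
$C\nu^{\vartheta N}=o(\omega^N)$ of $\tK$.

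Take a point of $\tK$ nearest to $y$. Its local unstable leaf meets the local
center-stable leaf of $y$ at a point $y'\in\tK$. The local stable leaf of $y'$
meets the fiber of $y$ at a point $y''$. By uniform transversality, $y'$ and
$y''$ are within $o(\omega^N)$ of $y$. Replace $y$ by $y''$. The sequence remains
fine. Now the entire forward orbit of the last point stays within a distance
$o(1)$ of $\tK$.

\medskip\noindent{\em Passing to the limit.}
Fix $\ell\leq\ell_*$ and apply (iii) to each chain. Translate by $\Gamma$ and
take a convergent subsequence. The limit is an $(n+1)$-chain in $\tK$, with
length between $\ell$ and $C\ell$ and distortion at most $C\ell^\alpha$. Letting
$\ell\to0$ proves the claim.

\medskip

For each $n\geq1$, take a very short $n$-chain in $\tK$ with distortion less
than $1$. Move its first point to an expanding point by Lemma~\ref{SH}, and
apply (iii) with $\ell=\ell_*$. The resulting chain lies in $\tK$. Its length is
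between $\ell_*$ and $C\ell_*$, and its distortion is bounded independently of
$n$, so its gaps are $O(1/n)$. Letting $n\to\infty$, we find an arc $J\subset K$
of positive length.

The points $S_sU_up$, with $p$ interior to $J$, form an open set, and their
forward orbits approach $K$. Recurrent points are dense, so this open set lies
in $K$. By ergodicity $\mu(K)=1$, and so $K=M$. This contradiction proves
Theorem III.\eproof

\head{Proof of Theorem I for weakly mixing $g$}Let $D=1$, and let $g$ be weakly
mixing but not accessible. Since $M$ is connected, the union $K$ of the non-open
accessibility classes is nonempty. It is $G^u$-invariant.

Suppose that two leaves of $\tK$ cross. Then there are $p,q\in\tK$ and $s$ for
which the function $\Delta$ in $(*)$ takes both signs. It vanishes somewhere, so
$p$ and $q$ lie in one class. This class contains all the points
$U_{-u}S_sU_uq$, which fill an arc of positive length. The class therefore has
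interior, and being an orbit of a group of homeomorphisms, it is open. This
contradicts the definition of $K$.

So Lemma~\ref{height} applies. On each fiber, $H$ is nondecreasing and
integer-valued, and $H\circ T=H+1$. Hence it has exactly one jump modulo $T$.
The jumps define a $g$-invariant Borel section of $\pi$. In each fiber, take the
first atom at or after this section. These atoms form an invariant set of
measure $1/k$, and so $k=1$. Every element of $Z(g)$ then fixes almost every
point. Thus $Z(g)$ is trivial, and 1--3 hold.\eproof

\end{document}
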